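# Spectral inequalities for polyharmonic operators and elliptic systems under arbitrary elliptic boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lebeau–Robbiano spectral inequality for $(-\Delta_g)^m$, for every $m$ and every self-adjoint elliptic boundary condition. The exponent is sharp, the metric is Lipschitz, the boundary is $C^{1,1}$, and the observation set is any set of positive measure. This solves a problem of Zongo and Robbiano and proves a conjecture of Le Rousseau and Robbiano. The same inequality holds for all self-adjoint elliptic systems with analytic coefficients, without analyticity of the boundary. The boundary condition enters the proof only through a Bernstein inequality.

## 1. Introduction

Let $A$ be a self-adjoint elliptic operator of order $r$ on a domain $\Omega$, and let $X_\mu=\operatorname{Ran}\mathbf 1_{[-\mu,\mu]}(A)$. The *spectral inequality* from a set $E\subset\Omega$ is

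$$\|u\|_{L^2(\Omega)}\le e^{C\mu^{1/r}}\|u\|_{L^2(E)},\qquad u\in X_\mu,\quad \mu\ge1. \tag{SI}$$

### Previous results

**Order two.** For the Laplacian, (SI) is due to Lebeau, Robbiano, Jerison and Zuazua [LR1, JL, LZ]. Burq and Moyano [BM] allow Lipschitz metrics, $C^{1,1}$ boundaries and measurable $E$, with Dirichlet or Neumann conditions. Le Balc'h and Thabouti [LT] treat singular potentials with Dirichlet conditions. For the flat Dirichlet Laplacian, [AEWZ] covers locally star-shaped Lipschitz domains.

**Order four.** Le Rousseau and Robbiano [LRR] proved (SI) for the clamped bi-Laplacian, with smooth metric and boundary and open $E$. In their introduction they conjecture that $W^{1,\infty}$ principal coefficients suffice. Zongo and Robbiano [ZR] treated smooth Lopatinskii–Shapiro conditions for $\Delta^2$, assuming that these conditions also hold for $D_s^4+\Delta^2$. They pose the case of $(-\Delta)^m$, $m\ge3$, as a problem [ZR, §1.4]. The general boundary Carleman estimates of [BL1] do not settle it, since sub-ellipticity fails for such products.

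**Higher order and systems.** Spectral and parabolic observability inequalities are known when both the coefficients and the boundary are analytic [AE, EMZ1, EMZ2].

### New results

Let $n\ge2$. We consider two classes of operators.

**(L)** $\Omega$ is a connected open set with nonempty boundary in a closed smooth $n$-manifold $M$. This covers bounded Euclidean domains and compact manifolds with boundary. We are given a Lipschitz metric $g$ and a positive Lipschitz density $\rho$ on $M$, and
$$\Delta=\rho^{-1}\partial_i(\rho g^{ij}\partial_j),\qquad P=(-\Delta)^m,\qquad r=2m.$$
Integrals are taken with respect to $\rho$. The equation $Pu=f$ includes the requirement $u,\Delta u,\dots,\Delta^{m-1}u\in H^2_{\rm loc}(\Omega)$.

**(A)** $\Omega\subset\mathbb R^n$ is bounded, open and connected. $P$ is an $N\times N$ differential system of order $r\ge1$ with coefficients analytic near $\overline\Omega$. Its principal symbol $p(x,\xi)$ is Hermitian, and invertible for $\xi\ne0$.

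A *realization* of $P$ is a self-adjoint operator $A$ in $L^2(\Omega)$ with $Au=Pu$ on $D(A)$. We call it *regular* if $D(A)\subset H^r(\Omega)$, or if $r$ is even and $D(|A|^{1/2})\subset H^{r/2}(\Omega)$.

**Theorem 1.** *Let $A$ be a regular realization of $P$, and let $E\subset\Omega$ have positive measure.*

*(a) If $\partial\Omega$ is $C^{1,1}$, then (SI) holds in both cases (L) and (A).*

*(b) If $\partial\Omega$ is only $C^1$, then in case (L) it holds with $\mu^{\beta/r}$ in place of $\mu^{1/r}$, for every $\beta>1$.*

Part (a) solves the problem of [ZR], removes their extra assumption for $m=2$, and proves the conjecture of [LRR]. Section 5 gives the details and the consequences for null controllability.

The exponent $1/r$ cannot be lowered, even for powers of the Dirichlet Laplacian [JL]. Regularity cannot simply be dropped, because the kernel of the Krein Laplacian contains all $L^2$ harmonic functions.

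Theorem 1 follows from a statement in which no boundary condition appears. In case (L), distances and balls refer to a fixed smooth auxiliary metric. Put $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Omega_t=\{x\in\Omega:d(x)>t\}$. Write $\|\cdot\|_G$ for the $L^2(G)$ norm and $\|\cdot\|=\|\cdot\|_\Omega$.

**Theorem 2.** *Let $E\subset\Omega$ have positive measure. Suppose that $\Lambda\ge1$, $u\in L^2(\Omega)$, and for all $k\ge0$*

$$\|P^ku\|\le\Lambda^{rk}\|u\|,\qquad \|P^ku\|\le2\|P^ku\|_{\Omega_{1/\Lambda}}. \tag{H}$$

*(a) If $\partial\Omega$ is $C^{1,1}$, then $\|u\|\le e^{C\Lambda}\|u\|_E$ in both cases.*

*(b) If $\partial\Omega$ is $C^1$ and $\beta>1$, then $\|u\|\le e^{C\Lambda^\beta}\|u\|_E$ in case (L).*

*The constant $C$ is independent of $u$ and $\Lambda$.*

### Method

The main idea comes from Bellassoued and Le Rousseau's work on transmission problems [BL2, Lemma 4.1]; see also [BL1, LR2]. They factor the conjugated symbol as a polynomial in the conormal variable. A factor whose roots lie in the lower half-plane satisfies an estimate up to the boundary *without any boundary condition*.

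We choose the weight so steep that, at the tangential frequencies carrying most of the mass, **all** roots lie in the lower half-plane. We use this only in a layer of width $\eta\Lambda^{-1}\log\Lambda$, where the weight costs a small power of $\Lambda$. It follows that a polynomial fraction of the mass lies beyond the layer. From that depth, an interior Carleman estimate with any polynomial loss gives the sharp exponent. Multiple characteristics are therefore harmless. In case (A) we use the same low-frequency principle in dual form.

## 2. Reductions

**Theorem 2 implies Theorem 1.** By regularity, the closed graph theorem and interpolation between Sobolev norms,
$$\|v\|_{H^1(\Omega)}\le C\mu^{1/r}\|v\|,\qquad v\in X_\mu .$$
Integrating the derivative of $|v|^2$ along lines transversal to the boundary, in graph charts, gives
$$\|v\|^2_{\Omega\setminus\Omega_t}\le Ct\|v\|\,\|v\|_{H^1(\Omega)}.$$
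Take $\Lambda=K\mu^{1/r}$ with $K$ large. Then $\|v\|\le2\|v\|_{\Omega_{1/\Lambda}}$ for all $v\in X_\mu$. Since $A$ maps $X_\mu$ to itself with norm at most $\mu\le\Lambda^r$, every $u\in X_\mu$ satisfies (H). ∎

**Conventions.** Hypothesis (H) persists when $\Lambda$ increases, so we assume that $\Lambda$ is large. We normalize $\|u\|=1$ and shrink $E$ to a compact subset of one chart in $\Omega$. We set
$$\delta=1/\Lambda,\qquad \Omega^*=\Omega_{\delta/8},\qquad \varepsilon=\|u\|_E\le1.$$
The constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line. They never depend on $u$ or $\Lambda$.

Fix $R_0\in(0,1]$, small enough that normal coordinates on balls of radius $R_0$ are uniformly controlled. If $\partial\Omega$ is $C^{1,1}$, we have two standard facts, after decreasing $R_0$.

- **(G1)** Each $x\in\Omega$ lies in a ball $B(y,R_0)\subset\Omega$ with $\operatorname{dist}(x,y)=\max(R_0-d(x),0)$.
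- **(G2)** In normal coordinates at $p\in\partial\Omega$, with the $x_n$-axis along the inner normal, the signed distance to $\partial\Omega$ is $x_n+O(|x|^2)$, uniformly in $p$.

## 3. Proof of Theorem 2 in case (L)

### 3.1. A second-order system

**Lemma 3.** *Let $f$ take values in a Hilbert space, with $f,\Delta^mf\in L^2(\Omega)$ and $\Delta^jf\in H^2_{\rm loc}(\Omega)$ for $j<m$. Then*
$$\delta^{2j}\|\Delta^jf\|_{\Omega^*}\le C\big(\|f\|+\delta^{2m}\|\Delta^mf\|\big),\qquad 0\le j\le m .$$

*Proof.* Choose $\chi\in C_c^\infty(\Omega;[0,1])$ with $\chi=1$ on $\Omega^*$, $|\nabla\chi|\le C\Lambda$ and $|\Delta\chi|\le C\Lambda^2$. Put $f_j=\delta^{2j}\Delta^jf$, $b_0=\|f\|$, and $b_j=\|\chi^{2j}f_j\|$ for $j\ge1$.

For $1\le j<m$, Caccioppoli's inequality gives $\delta\|\chi^{2j+1}\nabla f_j\|\le C(b_j+b_{j+1})$. Hence
$$b_j^2=\big(f_{j-1},\delta^2\Delta(\chi^{4j}f_j)\big)\le Cb_{j-1}(b_j+b_{j+1}).$$
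Thus $b_j\le\kappa b_{j+1}+C_\kappa b_{j-1}$ for every $\kappa>0$. By induction on $j$, $b_j\le\kappa b_{j+1}+C_\kappa b_0$ for every $\kappa>0$. The claim follows. ∎

Applying the lemma to each $\Delta^{mk}u$ gives
$$\|\Delta^ju\|_{\Omega^*}\le C\Lambda^{2j}\qquad\text{for all }j\ge0. \tag{1}$$

Let $(e_k)_{k\ge0}$ be the standard basis of $\ell^2$. Define a weighted shift by
$$Te_0=0,\qquad Te_k=a_ke_{k-1},\qquad a_k=\min\big(\sqrt{k\Lambda^3},\,2\Lambda^2\big).$$
The commutator $[T,T^*]$ is diagonal, with entries $a_{k+1}^2-a_k^2$. Therefore
$$\|T\|\le2\Lambda^2,\qquad \|[T,T^*]\|\le\Lambda^3. \tag{2}$$

Put $w_0=1$ and $w_k=(a_1\cdots a_k)^{-1}$. Then
$$w_k\Lambda^{2k}=2^{-k}\prod_{i=1}^k\max\big(\sqrt{4\Lambda/i},1\big)\le2^{-k}\sup_j\sqrt{(4\Lambda)^j/j!}\le2^{-k}e^{2\Lambda}. \tag{3}$$

Define the $\ell^2$-valued function
$$V=\sum_{k\ge0}w_{mk}\,(\Delta^{mk}u)\,e_{mk}.$$
By (H) and (3), $V\in L^2(\Omega;\ell^2)$. By construction $\Delta^mV=T^mV$. Interior estimates applied to the components show that all $\Delta^jV$ lie in $H^2_{\rm loc}$. The second part of (H) gives $\|V\|\le2\|V\|_{\Omega_\delta}$.

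Let $\omega=e^{2\pi i/m}$, and set
$$V_0=V,\qquad V_{j+1}=\delta^2(\Delta-\omega^jT)V_j. \tag{4}$$
Then $V_m=\delta^{2m}(\Delta^m-T^m)V=0$. So $Z=(V_0,\dots,V_{m-1})$ solves
$$\delta^2\Delta Z=SZ, \tag{5}$$
where $S$ is an operator on $(\ell^2)^m$, independent of $x$, with $\|S\|\le3$.

Put $\mathcal N=\|Z\|_{\Omega^*}$. Lemma 3 and (2) give $\mathcal N\le C\|V\|$. Since $u$ is a component of $V$, and $V$ is a component of $Z$, we obtain
$$\tfrac12\le\mathcal N\le C_*\|Z\|_{\Omega_\delta}. \tag{6}$$

### 3.2. Crossing the boundary layer

**Lemma 4.** *Let $\partial\Omega$ be $C^{1,1}$. For every $\epsilon_0>0$ there is $\eta>0$ such that, for large $\Lambda$ and $\ell=\eta\delta\log\Lambda$,*
$$\|Z\|_{\Omega_\delta}\le\epsilon_0\mathcal N+\Lambda\|Z\|_{\Omega_\ell}.$$

*Proof.* **Localization.** Fix $p\in\partial\Omega$. Use the coordinates of (G2), rescaled by $x=\delta z$. Set
$$L=\Lambda^{1/4},\quad h=\eta\log\Lambda,\quad B_p=\{|z|<3L\},\quad Q=\{|z'|<2L,\ \tfrac12<z_n<4h\}.$$
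On $B_p$, the signed distance divided by $\delta$ equals $z_n+O(\Lambda^{-1/2})$. So, for large $\Lambda$, the $\frac14$-neighbourhood of $Q$ lies in $B_p\cap\Omega^*$. Likewise, the $\frac14$-neighbourhood of $Q\cap\{z_n>3h\}$ lies in $B_p\cap\Omega_\ell$.

Let $\mathcal N_p$ and $\mathcal N_p'$ be the $L^2(dz)$ norms of $Z$ on $B_p\cap\Omega^*$ and $B_p\cap\Omega_\ell$. Interior estimates for (5) give
$$\|Z\|_{H^2(Q)}\le C\mathcal N_p,\qquad \|Z\|_{H^2(Q\cap\{z_n>3h\})}\le C\mathcal N_p'.$$

On the half-space $\mathbb H=\{z_n>\frac12\}$, put $W=\chi(z'/L)\,\zeta(z_n)Z$. Here $\chi\in C_c^\infty(\{|z'|<2\})$ equals $1$ on the unit ball. The function $\zeta$ equals $1$ for $z_n\le3h$, vanishes for $z_n\ge4h$, and has bounded derivatives. No cutoff is made at $\partial\mathbb H$.

Let $P_0=g^{ij}(p)\partial_{z_i}\partial_{z_j}$. On $Q$, the coefficients of $\delta^2\Delta-P_0$ are $O(\delta L)$. The derivatives of $\chi(z'/L)$ are $O(1/L)$. Therefore
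$$\|(P_0-S)W\|_{\mathbb H}\le C\big(\Lambda^{-1/4}\mathcal N_p+\mathcal N'_p\big). \tag{7}$$

**High frequencies.** For $\kappa\ge1$, let $\Pi$ be the Fourier projection in $z'$ onto $\{|\xi'|\le\kappa\}$. Then
$$\|(1-\Pi)W\|_{\mathbb H}\le\kappa^{-1}\|\nabla W\|_{\mathbb H}\le C\kappa^{-1}\mathcal N_p. \tag{8}$$

**Low frequencies.** The operator $e^{\sigma z_n}P_0e^{-\sigma z_n}$ has symbol
$$-g^{nn}(p)\prod_\pm\big(\xi_n-(\alpha_\pm(\xi')-i\sigma)\big),\qquad |\alpha_\pm(\xi')|\le C|\xi'|.$$
Take $\sigma$ to be a large fixed multiple of $\kappa$. Then, for $|\xi'|\le\kappa$, both roots have imaginary part at most $-\sigma/2$. We may also assume $g^{nn}(p)\sigma^2/4\ge4$.

If $\operatorname{Im}\alpha<0$ and $v\in H^1(\frac12,\infty)$, then, with $D_n=-i\partial_{z_n}$,
$$\operatorname{Im}\big((D_n-\alpha)v,v\big)=\tfrac12|v(\tfrac12)|^2+|\operatorname{Im}\alpha|\,\|v\|_{L^2}^2 .$$
Thus $\|(D_n-\alpha)v\|_{L^2}\ge|\operatorname{Im}\alpha|\,\|v\|_{L^2}$, whatever the boundary value of $v$.

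Apply this to both factors and use Plancherel's theorem. Since $\|S\|\le3$ and $\Pi$ commutes with $P_0-S$, we get
$$\|\Pi W\|_{\mathbb H}\le\|e^{\sigma z_n}\Pi W\|_{\mathbb H}\le\|e^{\sigma z_n}(P_0-S)\Pi W\|_{\mathbb H}\le e^{4\sigma h}\|(P_0-S)W\|_{\mathbb H}.$$
Choose $\eta=1/(32\sigma)$, so that $e^{4\sigma h}=\Lambda^{1/8}$. With (7) and (8), this gives
$$\|W\|_{\mathbb H}\le C(\kappa^{-1}+\Lambda^{-1/8})\mathcal N_p+C\Lambda^{1/8}\mathcal N'_p, \tag{9}$$
where $C$ is independent of $\kappa$ and $p$.

**Summation.** Let $p$ range over a maximal $\delta L/4$-separated subset of $\partial\Omega$. The balls $B_p$ have bounded overlap. The sets $\{|z'|<L,\ \frac12<z_n<3h\}$, on which $W=Z$, cover $\Omega_\delta\setminus\Omega_\ell$. Square (9) and sum over $p$. Taking first $\kappa$ and then $\Lambda$ large proves the lemma. ∎

### 3.3. An interior estimate with polynomial loss

The next proof is the classical Carleman computation (compare [FI]), with an almost normal operator as spectral parameter.

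**Lemma 5.** *Let $\Delta$ be as in (L) on the unit ball of $\mathbb R^n$. There are $\gamma,C\ge1$, depending only on $n$ and the ellipticity and Lipschitz bounds for $g,\rho$, with the following property.*

*Let $T$ be an operator on a Hilbert space $\mathcal H$ with $\|T\|\le2\lambda^2$ and $\|[T,T^*]\|\le\lambda^3$. Put $\varphi=e^{\gamma(1-|x|)}-1$. Then*
$$\tau^{3/2}\|e^{\tau\varphi}f\|_{L^2}\le C\|e^{\tau\varphi}(\Delta-T)f\|_{L^2}$$
*for all $\tau\ge C(1+\lambda)$ and all $\mathcal H$-valued $f\in H^2$ with compact support in $\{\frac14<|x|<1\}$.*

*Proof.* In this proof, gradients and lengths refer to $g$, and norms are taken on the unit ball. Write $\psi=1-|x|$, $\phi=e^{\gamma\psi}$, $Y=\nabla\varphi$ and $v=e^{\tau\varphi}f$. Put
$$L_1=\Delta+\tau^2|Y|^2,\quad L_2=-2\tau Y,\quad T_1=\tfrac12(T+T^*),\quad T_2=\tfrac12(T-T^*).$$
Then
$$e^{\tau\varphi}(\Delta-T)f=(L_1-T_1)v+(L_2-T_2)v-\tau(\Delta\varphi)v. \tag{10}$$

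The cross terms involving $T$ are
$$\operatorname{Re}(L_1v,T_2v)=0,\qquad \operatorname{Re}(T_1v,L_2v)=\tau\int\Delta\varphi\,\langle T_1v,v\rangle,$$
$$4\operatorname{Re}(T_1v,T_2v)=\|Tv\|^2-\|T^*v\|^2 .$$
Once $\gamma$ is fixed, their total contribution is $O(\tau\lambda^2+\lambda^3)\|v\|^2$.

Let $H$ be the $g$-Hessian of $\varphi$, which is bounded on the annulus. Put $q=|\nabla v|^2-\tau^2|Y|^2|v|^2$. Rellich's identity, which uses only first derivatives of $g$ and $\rho$, gives
$$2\operatorname{Re}(L_1v,L_2v)=4\tau\int\big(H(\nabla v,\nabla v)+\tau^2H(Y,Y)|v|^2\big)-2\tau\int(\Delta\varphi)\,q .$$
Now $H=\gamma^2\phi\,d\psi\otimes d\psi+O(\gamma\phi)$ and $\Delta\varphi=\gamma^2\phi|\nabla\psi|^2+O(\gamma\phi)$. So, with $C_1$ independent of $\gamma$,
$$2\operatorname{Re}(L_1v,L_2v)\ge\tau^3\int\big(4\gamma^4|\nabla\psi|^4-2C_1\gamma^3|\nabla\psi|^2\big)\phi^3|v|^2-\tau\int bq,$$
where $b=C_1\gamma\phi+2\gamma^2\phi|\nabla\psi|^2$ is Lipschitz. Fix $\gamma$ so large that the first term is at least $c\tau^3\|v\|^2$.

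Pairing $L_1v$ with $bv$ and with $v$ gives
$$\Big|\int bq\Big|\le C\big(\|L_1v\|+\|\nabla v\|\big)\|v\|,\qquad \|\nabla v\|\le\|L_1v\|+C\tau\|v\|.$$
Put $F=\|(L_1-T_1)v\|$, so that $\|L_1v\|\le F+2\lambda^2\|v\|$. Collecting the terms, we obtain
$$\|(L_1+L_2-T)v\|^2\ge F^2-C\tau F\|v\|+\big(c\tau^3-C\tau^2-C\tau\lambda^2-C\lambda^3\big)\|v\|^2.$$
For $\tau\ge C(1+\lambda)$ with $C$ large, the right side is at least $\frac c2\tau^3\|v\|^2$. The last term of (10) has norm $O(\tau)\|v\|$ and is absorbed. ∎

**Lemma 6.** *There is $C_0\ge1$ such that, whenever $B(y,R)\subset\Omega^*$, $R\le R_0$, $0<t\le\frac12$ and $\tau\ge C_0(1+\Lambda R)$,*
$$\|Z\|_{B(y,(1-t)R)}\le C_0\tau^m\big(e^{-t\tau}\mathcal N+e^{C_0\tau}\|Z\|_{B(y,R/2)}\big).$$

*Proof.* The case $t\le2/\tau$ is trivial, so assume $t>2/\tau$. Rescale normal coordinates so that $B(y,R)$ becomes the unit ball $B_1$. The rescaled coefficients have uniform bounds. With $\lambda=\Lambda R$, (4) becomes
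$$(\Delta-\omega^jR^2T)V_j=\lambda^2V_{j+1}.$$
By (2) and $R\le1$, each $\omega^jR^2T$ satisfies the hypotheses of Lemma 5.

Choose a cutoff $\chi$ equal to $1$ on $\{0.4\le|x|\le1-2/\tau\}$ and supported in $\{0.3\le|x|\le1-1/\tau\}$, with $k$-th derivatives $O(\tau^k)$. Lemma 5 gives
$$\tau^{3/2}\|e^{\tau\varphi}\chi V_j\|_{B_1}\le C\tau^2\|e^{\tau\varphi}\chi V_{j+1}\|_{B_1}+C\mathcal E,\qquad \mathcal E=\|e^{\tau\varphi}[\Delta,\chi]Z\|_{B_1}.$$
Since $V_m=0$, iteration yields $\|e^{\tau\varphi}\chi Z\|_{B_1}\le C\tau^{m/2-2}\mathcal E$.

We have $|\Delta Z|\le3\tau^2|Z|$, and $\tau\varphi\le C$ where $|x|\ge1-2/\tau$. Caccioppoli's inequality therefore gives
$$\mathcal E\le C\tau^2\big(\|Z\|_{B_1}+e^{C\tau}\|Z\|_{B_{1/2}}\big).$$
On $\{\frac12\le|x|\le1-t\}$ we have $\chi=1$ and $\varphi\ge t$. Scaling back proves the lemma. ∎

### 3.4. Reaching a fixed compact set

Put $\beta=1$ in the $C^{1,1}$ case. We show that there is a compact set $G\subset\Omega$, independent of $u$ and $\Lambda$, such that
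$$\mathcal N\le e^{C\Lambda^\beta}\|Z\|_G. \tag{11}$$

**The $C^{1,1}$ case.** Lemma 4 with $\epsilon_0=1/(2C_*)$, together with (6), gives
$$\mathcal N\le2C_*\Lambda\|Z\|_{\Omega_\ell}.$$
Cover $\Omega_\ell$ by $O(\Lambda^n)$ balls of radius $\delta$ centred in $\Omega_\ell$. Put $R=R_0-\delta$ and $t=\ell/2$. For large $\Lambda$ we have $\ell\ge4\delta$. By (G1), each small ball then lies in some $B(y,(1-t)R)$ with $B(y,R_0)\subset\Omega$.

Apply Lemma 6 with $\tau=K\Lambda$, where $K\ge2C_0$. Since $e^{-t\tau}=\Lambda^{-K\eta/2}$, we get
$$\mathcal N\le CK^m\Lambda^{n+m+1}\big(\Lambda^{-K\eta/2}\mathcal N+e^{C_0K\Lambda}\|Z\|_{\Omega_{R_0/2}}\big).$$
Fix $K$ with $K\eta/2>n+m+1$. For large $\Lambda$ the first term is absorbed, and (11) follows.

**The $C^1$ case.** Fix $\alpha\in(1,\beta)$. Choose $t\in(0,\frac1{12}]$ with $(6t)^\alpha\le t/(4C_0)$. For $p\in\partial\Omega$ with inner unit normal $\nu_p$, let $x_{p,s}=\exp_p(s\nu_p)$. Since $\partial\Omega$ is compact and $C^1$, there is $s_0\in(0,R_0]$ such that
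$$B(x_{p,s},(1-t)s)\subset\Omega\qquad\text{for all }p\text{ and }0<s\le s_0.$$
Set $D(s)=\mathcal N^{-1}\sup_p\|Z\|_{B(x_{p,s},s/2)}$.

Suppose that $\|Z\|_{\Omega_{ts_0}}\le e^{-\Lambda^\beta}\mathcal N$. We claim that
$$D(s)\le\exp(-\Lambda^\beta s^\alpha),\qquad \delta\le s\le s_0. \tag{12}$$
For $s\in[6ts_0,s_0]$ this holds because the balls lie in $\Omega_{ts_0}$. It remains to pass from $s$ to $6ts$ whenever $6ts\ge\delta$.

Put $R=(1-2t)s$. Then
$$B(x_{p,s},R)\subset\Omega_{ts}\subset\Omega^*,\qquad B(x_{p,6ts},3ts)\subset B(x_{p,s},(1-t)R).$$
Take $\tau=\Lambda^\beta s^\alpha/(2C_0)$. Since $\Lambda s\ge1$, we have $\tau\ge\Lambda^{\beta-\alpha}(\Lambda s)/(2C_0)$. So for large $\Lambda$, uniformly in $s$, Lemma 6 applies and gives
$$D(6ts)\le2C_0\tau^me^{-t\tau}\le e^{-t\tau/2}\le\exp\big(-\Lambda^\beta(6ts)^\alpha\big).$$
This proves (12).

Every $x\in\Omega$ equals $x_{p,d(x)}$ for a nearest boundary point $p$. Cover $\Omega_\delta\setminus\Omega_{ts_0}$ by $O(\Lambda^n)$ balls of radius $\delta/2$ centred in that set. By (12),
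$$\|Z\|_{\Omega_\delta}\le C\Lambda^n\exp(-\Lambda^{\beta-\alpha})\,\mathcal N.$$
This contradicts (6) for large $\Lambda$. Hence (11) holds with $G=\overline{\Omega_{ts_0}}$.

### 3.5. Reaching the set $E$

Combining (3), (4), (6) and (11), we obtain
$$1\le e^{C\Lambda^\beta}\sum_{k\ge0}2^{-k}\Lambda^{-2k}\|\Delta^ku\|_G. \tag{13}$$

As in [BM], we use the following case of a theorem of Logunov and Malinnikova [LM, Theorem 5.1].

> Let $U$ be a real solution of $\operatorname{div}(a\nabla U)=0$ in a bounded domain $O\subset\mathbb R^{n+1}$, with $a$ real, symmetric, uniformly elliptic and Lipschitz. Let $O'\Subset O$, and let $F\subset O'$ have $n$-dimensional Hausdorff content at least $c_0>0$. Then
> $$\sup_{O'}|\nabla U|\le C\big(\sup_F|\nabla U|\big)^\theta\big(\sup_O|\nabla U|\big)^{1-\theta},$$
> where $C$ and $\theta$ depend only on $a,O,O',c_0$.

Define
$$U(s,x)=\sum_{k\ge0}\frac{s^{2k+1}}{(2k+1)!}(-\Delta)^ku(x).$$
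By (1), $U$ is entire in $s$, and $\|U(s)\|_{\Omega^*}\le Ce^{\Lambda|s|}$. For real $s$ it solves $(\partial_s^2+\Delta)U=0$, with $U(0)=0$ and $\nabla_{s,x}U(0,x)=(u(x),0)$. Interior estimates give $|\nabla U|\le e^{C\Lambda}$ on each fixed compact subset of $\mathbb R\times\Omega$.

By Chebyshev's inequality, $|u|\le C\varepsilon$ on a set $E'\subset E$ with $|E'|\ge|E|/2$. Apply the quoted theorem to $\operatorname{Re}U$ and $\operatorname{Im}U$, first with $F=\{0\}\times E'$ and then along a fixed finite chain of charts. This bounds $|\nabla U|$, and hence $|U|$, by $e^{C\Lambda}\varepsilon^\theta$ on $[-1,1]\times G$.

The function $\log\|U(s)\|_G$ is subharmonic in $s\in\mathbb C$. The two-constants theorem in $\{|s|<3\}\setminus[-1,1]$ gives $\|U(s)\|_G\le e^{C\Lambda}\varepsilon^\theta$ on $|s|=2$, with a smaller $\theta$. By Cauchy's inequalities,
$$\|\Delta^ku\|_G\le(2k+1)!\,e^{C\Lambda}\varepsilon^\theta,\qquad k\ge0. \tag{14}$$

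Let $k_0=\lceil K\Lambda^\beta\rceil$ with $K$ large. By (1), the terms with $k>k_0$ contribute at most $\frac12$ to (13). For $k\le k_0$ we use (14) and
$$(2k+1)!\,\Lambda^{-2k}\le(2k_0+1)(2k_0/\Lambda)^{2k_0}.$$
If $\beta=1$, this gives $1\le e^{C\Lambda}\varepsilon^\theta$, which is Theorem 2(a) in case (L). If $\beta>1$, it gives $1\le e^{C\Lambda^\beta\log\Lambda}\varepsilon^\theta$. Since $\beta>1$ is arbitrary, Theorem 2(b) follows. ∎

## 4. Proof of Theorem 2 in case (A)

Low frequencies are again controlled without a boundary condition. Analyticity lets us do this by Holmgren–John duality [Jo], on interior spheres instead of $\partial\Omega$. By (H) and ellipticity, $u$ is smooth in $\Omega$.

**Lemma 7.** *There are $r_0,C>0$ such that, for every ball $B\Subset\Omega$ with radius in $[R_0/2,R_0]$ and every $\xi\in\mathbb R^n$,*
$$\Big|\int_Bu(x)e^{-ix\cdot\xi}dx\Big|\le Ce^{|\xi|}\,\mathcal O,\qquad \mathcal O:=\sum_{k\ge0}\frac{\|P^ku\|_{\Omega_{r_0}}}{(rk)!}.$$

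*Proof.* Let $P^*$ be the formal adjoint of $P$. The analytic hypersurface $\mathbb R\times\partial B$ is noncharacteristic for $P^*-\partial_s^r$. We use the linear Cauchy–Kovalevskaya theorem [Tr, §17] in the following form.

There are $r_0,C>0$ such that, for every entire $F$, the solution of $(P^*-\partial_s^r)w=F$ with zero Cauchy data on this hypersurface is analytic near $\{0\}\times\Sigma$, where $\Sigma=\{x\in\mathbb R^n:\operatorname{dist}(x,\partial B)\le2r_0\}$. Moreover,
$$\|w(0,\cdot)\|_{C^r(\Sigma)}\le C\sup\{|F(s,x)|:(s,x)\in\mathbb C^{1+n},\ |s|\le1,\ \operatorname{dist}(x,\partial B)\le1\}.$$
The constants are uniform in $B$, since the radii are bounded below and the coefficients are analytic near $\overline\Omega$.

Fix a unit vector $v\in\mathbb C^N$, and put $h_{-1}=e^{ix\cdot\xi}v$. Define analytic germs $h_k$ along $\partial B$ by $P^*h_k=h_{k-1}$, with zero Cauchy data. For $F=s^{rk}h_{-1}$, the solution above is
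$$w=\sum_{j=0}^kh_j\,\partial_s^{rj}(s^{rk}),$$
and so $w(0,\cdot)=(rk)!\,h_k$. Thus $h_k$ extends to $\Sigma$, and
$$\|h_k\|_{C^r(\Sigma)}\le Ce^{|\xi|}/(rk)!. \tag{15}$$

Let $\chi$ be a cutoff supported in $\Sigma$ and equal to $1$ within distance $r_0$ of $\partial B$. Put $I_k=(P^ku,\chi h_{k-1})_{L^2(B)}$. Since $h_k$ has zero Cauchy data, Green's formula has no boundary term, and
$$I_k=I_{k+1}-\big(P^ku,[P^*,\chi]h_k\big)_{L^2(B)}.$$
By (H) and (15), $I_k\to0$. Inside $B$, both $[P^*,\chi]h_k$ and $1-\chi$ vanish outside $\Omega_{r_0}$. Summing over $k$ and using (15) gives $|I_0|\le Ce^{|\xi|}\mathcal O$. Finally, $|(u,(1-\chi)h_{-1})_{L^2(B)}|\le C\mathcal O$. ∎

**Reaching a compact set.** Choose $\zeta\in C_c^\infty(\Omega_{\delta/4};[0,1])$ with $\zeta=1$ on $\Omega_{\delta/2}$ and $|\nabla\zeta|\le C\Lambda$. Interior elliptic estimates at scale $\delta$ give
$$\|\nabla(\zeta u)\|\le C\Lambda\big(\|u\|+\delta^r\|Pu\|\big)\le C\Lambda.$$
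Let $\Gamma$ be a Schwartz function with $\int\Gamma=1$ and $\widehat\Gamma$ supported in the unit ball. Put $\Gamma_\nu=\nu^n\Gamma(\nu\,\cdot)$, where $\nu=K\Lambda$ and $K\ge1$. Then
$$\|\zeta u-\Gamma_\nu*(\zeta u)\|_{\mathbb R^n}\le C/K,\qquad \int_{|x|\ge\delta/2}|\Gamma_\nu|\le C/K. \tag{16}$$

For $x\in\Omega_\delta$, (G1) gives a ball $B$ of radius $R_0-\delta/2$ with $B(x,\delta/2)\subset B\subset\Omega_{\delta/2}$. Split the convolution at $x$ into integrals over $B$ and its complement. Fourier inversion and Lemma 7 bound the first integral, so
$$|\Gamma_\nu*(\zeta u)(x)|\le C\nu^ne^\nu\mathcal O+\big((|\Gamma_\nu|\mathbf 1_{|\cdot|\ge\delta/2})*|\zeta u|\big)(x).$$
By (H), (16) and Young's inequality,
$$\tfrac12\le\|u\|_{\Omega_\delta}\le C/K+C\nu^ne^\nu\mathcal O.$$
Fixing $K$ large, we obtain
$$1\le e^{C\Lambda}\mathcal O. \tag{17}$$

**Reaching $E$.** Define
$$U(s,x)=\sum_{k\ge0}\frac{(i^{r+1}s^r)^k}{(rk)!}P^ku(x).$$
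Then $\|U(s)\|\le e^{\Lambda|s|}$, $U(0)=u$ and $(\partial_s^r-i^{r+1}P)U=0$. The principal symbol of this system is $i^r(\sigma^r-ip(x,\xi))$. It is elliptic because $p$ is Hermitian and invertible for $\xi\ne0$.

Fix a connected compact set $G$ with $E\cup\Omega_{r_0}\subset G\subset\Omega$. We use two classical facts.

1. Solutions of an elliptic system with analytic coefficients extend holomorphically to a fixed complex neighbourhood of any compact subset of their domain. There they are bounded by a constant times their $L^2$ norm [MN].
2. If $f$ is holomorphic and $|f|\le M_0$ in a fixed complex neighbourhood of $G$, then $|f|\le CM_0^{1-\theta}\|f\|_E^\theta$ in a smaller fixed complex neighbourhood. This is propagation of smallness from measurable sets [Ve, AE], followed by the two-constants theorem.

Together they give $|u|\le Ce^\Lambda\varepsilon^\theta$ in a fixed complex neighbourhood of $G$. Apply Cauchy's inequalities $k$ times, shrinking the neighbourhood by $c/k$ each time. This gives
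$$\|P^ku\|_G\le C^{k+1}(rk)!\,e^\Lambda\varepsilon^\theta .$$
Use this bound for $k\le k_0$, and (H) for $k>k_0$. We obtain
$$\mathcal O\le C^{k_0+1}e^\Lambda\varepsilon^\theta+2^{-k_0}e^{2\Lambda}.$$
Take $k_0=\lceil K\Lambda\rceil$ with a new large $K$. The last term then contributes at most $\frac12$ to (17). Hence $1\le e^{C\Lambda}\varepsilon^\theta$, which completes the proof of Theorem 2. ∎

## 5. Consequences

**The problem of Zongo and Robbiano.** Take smooth data and Lopatinskii–Shapiro boundary operators $B_1,\dots,B_m$. Suppose that $(-\Delta)^m$ is self-adjoint on
$$\{u\in H^{2m}(\Omega):B_ju|_{\partial\Omega}=0,\ 1\le j\le m\}.$$
This realization is regular by definition, so (SI) holds for every $m$. No condition on $D_s^{2m}+(-\Delta)^m$ is needed.

**The conjecture of Le Rousseau and Robbiano.** For a Lipschitz metric, the clamped bi-Laplacian $A$ is the operator of the closed form $\|\Delta u\|^2$ on $H_0^2(\Omega)$. We check that it is a realization in our sense.

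If $u\in D(A)$, then $w=\Delta u\in L^2$ satisfies $(w,\Delta v)=(Au,v)$ for all $v\in H_0^2(\Omega)$. Take $v=\chi(1-\Delta)^{-1}f$, with real $\chi\in C_c^\infty(\Omega)$, $f\in L^2(M)$, and the inverse taken on $M$. This gives
$$|(\chi w,f)|\le C_{u,\chi}\|(1-\Delta)^{-1}f\|_{H^1(M)}\le C'_{u,\chi}\|f\|_{H^{-1}(M)}.$$
Hence $w\in H^1_{\rm loc}$, and elliptic regularity gives $w\in H^2_{\rm loc}$ with $\Delta w=Au$. Since $D(A^{1/2})=H_0^2(\Omega)$, the realization is regular. So (SI) holds with exponent $\mu^{1/4}$.

**Other boundary conditions.** Theorem 1 covers every realization defined by a closed form with domain in $H^{r/2}(\Omega)$. This includes nonlocal conditions, and mixed conditions with no regularity of the partition of the boundary. Case (A) includes fully anisotropic elasticity with a constant or analytic positive definite stiffness tensor, and clamped, free or mixed boundary. Part (b) includes the Neumann and Robin Laplacians on $C^1$ domains.

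**Corollary 8.** *In either part of Theorem 1, suppose that $r\ge2$ and $A$ is bounded below. For every $t_0\in(0,1]$ and $y_0\in L^2(\Omega)$, there is $f\in L^2((0,t_0)\times E)$ such that the solution of*
$$\partial_ty+Ay=\mathbf 1_Ef,\qquad y(0)=y_0,$$
*satisfies $y(t_0)=0$. In part (a), one can take $\|f\|_{L^2}\le\exp\big(Ct_0^{-1/(r-1)}\big)\|y_0\|$.*

*Proof.* We use Miller's form of the Lebeau–Robbiano method [Mi]. For a nonnegative self-adjoint operator, a spectral inequality with constant $e^{C\mu^\alpha}$, $0<\alpha<1$, implies null controllability in time $t_0$ with cost $\exp(Ct_0^{-\alpha/(1-\alpha)})$. Apply this to $A+c$ for large $c$. Take $\alpha=1/r$ in part (a), and $\alpha=\beta/r$ with $1<\beta<2$ in part (b). ∎
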